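\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\def\p{\partial}
\def\cA{\mathcal A}
\def\cR{\mathcal R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title{An inverse spectral problem for the Dirichlet-to-Neumann map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Steklov spectrum of a compact Riemannian manifold of dimension at least four determines the Taylor series of the metric at the boundary, among all metrics with the same restriction to the boundary. We assume that the boundary is negatively curved with simple length spectrum and that its second fundamental form is generic. Such a result was known within a fixed conformal class. Spectral rigidity under deformations follows, as does a uniqueness theorem for real-analytic metrics. The proof computes the difference of two boundary operators recursively in the normal distance, keeping at each order only the part of the symbol which is most singular on the complex null cone.
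\end{abstract}

\section{Introduction}

Much is known about recovering a Riemannian metric from its Dirichlet-to-Neumann map, and rather little about recovering it from the eigenvalues of that map, the Steklov spectrum. The operator determines the Taylor series of the metric at the boundary~\cite{lu} and determines a real-analytic manifold~\cite{lau}; a proof for smooth manifolds has recently been announced~\cite{oai}. How much of this survives when only the eigenvalues are given is the inverse Steklov problem, surveyed in~\cite{gp,cggs}. The strongest answer we know without a symmetry assumption is due to Florentin~\cite{fl}. If the geodesic flow of the boundary is Anosov with simple length spectrum, then the Steklov spectrum determines the Taylor series of a metric \emph{in a given conformal class}. This is the recovery of one unknown function. To our knowledge the case of an unknown metric tensor has remained open. We solve it here for generic metrics with negatively curved boundary in dimension at least four. The starting point is the method of Joshi and Lionheart~\cite{jl}, also used in~\cite{jmcd}, in which two boundary operators are embedded in families parametrized by the normal distance and only their difference is computed.

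Throughout, $M$ is a smooth compact connected orientable Riemannian manifold of dimension $n=d+1\ge3$. Its boundary $\Sigma$ need not be connected, and has induced metric $h$. In boundary normal coordinates the metric is $dt^2+h_t$ with $h_0=h$, and by its Taylor series we mean that of $h_t$ at $t=0$. The map $\Lambda$ takes a function on $\Sigma$ to the outward normal derivative of its harmonic extension. We say that $h$ has \emph{simple length spectrum} if closed geodesics, primitive or not, have equal length only when they agree up to parametrization and orientation. This holds for generic $h$~\cite{ab}.

We write $\Psi^\mu$ for the classical pseudo-differential operators of order $\mu$ on $\Sigma$, and $\sigma_\mu$ for the principal symbol; see~\cite{shubin}. An operator is \emph{real} if it commutes with complex conjugation. The principal and subprincipal symbols of a real self-adjoint operator are real and even in $\xi$. The map $\Lambda$ is a real self-adjoint element of $\Psi^1$ with principal symbol $|\xi|$.

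Using $h$, we regard a symmetric $j$-tensor on $\Sigma$ as a homogeneous polynomial of degree $j$ on $T^*\Sigma$. Let $X$ be the Hamilton vector field of $|\xi|^2/2$. It generates the geodesic flow, and acts on polynomials as the symmetrized covariant derivative. Let $R^j$ be the bundle of homogeneous polynomials of degree $j$ modulo multiples of $|\xi|^2$, which is isomorphic to the bundle of trace-free tensors, and write $[u]$ for the class of $u$. As $X|\xi|^2=0$, the operator $X$ is a derivation of the commutative ring $\cR=\bigoplus_jC^\infty(\Sigma;R^j)$, raising the degree by one.

Call a symmetric $2$-tensor with class $S\in C^\infty(\Sigma;R^2)$ \emph{admissible} if, for $\epsilon=0$ and for $\epsilon=1$, every smooth real solution $k,V,W,Z$, of degrees $2,1,3,5$, of
\begin{equation}\label{sys}
XV=k,\qquad XW=Tk,\qquad XZ=T^2k+\tfrac{\epsilon}{3}k^3,\qquad\text{where }T=S+\epsilon k,
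\end{equation}
has $k\equiv0$.

Earlier results on the inverse Steklov problem have mostly concerned special geometries. The spectrum of a surface determines the lengths of its boundary components~\cite{gpps}. It determines the ball among domains in $\mathbb R^3$ with connected boundary~\cite{ps}, and the warping function of a warped product on a ball~\cite{dkn}. Some hypothesis is necessary, since there are many isospectral manifolds which are not isometric~\cite{ghw}. Our main result is the following.

\begin{thm}\label{main}
Let $(\Sigma,h)$ be a closed negatively curved manifold of dimension $n-1\ge2$ with simple length spectrum.

\noindent(i) If $n\ge4$, the admissible tensors form a residual subset of the smooth symmetric $2$-tensors on $\Sigma$. Moreover there is an $N=N(n)$ with the following property. If a finite-dimensional space $\mathcal E$ of such tensors spans the $N$-jets at every point, then almost every element of any translate of $\mathcal E$ is admissible.

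\noindent(ii) Let $M_1$ and $M_2$ have boundary $(\Sigma,h)$ and the same Steklov spectrum. If the second fundamental form of $M_1$ is admissible, then the two metrics have the same Taylor series at the boundary. The same conclusion holds for every $n\ge3$, without admissibility, if both metrics are Einstein.
\end{thm}

In the admissible case nothing is assumed about the second fundamental form of $M_2$, and the metrics need not be close. The space $\mathcal E$ can be taken to consist of real-analytic tensors when $\Sigma$ is real-analytic, so part (i) applies in that category too.

As in~\cite{fl}, the wave trace gives the integrals over closed geodesics of the first term in which the two symbols differ. In a conformal class this is enough. For a general metric it leaves a vector field undetermined at each order, and that vector field is not a change of coordinates, since these are already fixed. We remove it by finding two further conditions hidden in the lower order terms, namely the last two equations of (\ref{sys}).

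The theorem has limits. When $n=3$ the operator $X$ has finite-dimensional cokernel, so no tensor is admissible, and we settle only the Einstein case. We also say nothing about umbilic boundaries of non-Einstein metrics. Thus our result does not contain that of~\cite{fl}. Finally, we take $h$ as given, except for the deformations considered in Section~\ref{data}.

\section{Spectral data}\label{data}

We use two known results. The first is the theorem of Croke and Sharafutdinov~\cite{cs}, due for surfaces to Guillemin and Kazhdan~\cite{gk}. On a closed negatively curved manifold, a smooth symmetric $j$-tensor whose integral over every closed geodesic vanishes is $Xa$ for a smooth symmetric $(j-1)$-tensor $a$. If $j=0$ it is zero.

The second is the trace formula of Duistermaat and Guillemin~\cite{dg}. Let $P\in\Psi^1$ be self-adjoint with principal symbol $|\xi|$. For $s>0$ the distribution $\Tr e^{-isP}$ is smooth away from the lengths of closed geodesics. Let $L$ be such a length, $\chi$ a narrow cutoff equal to one near $L$, and $U(s)$ a smooth family in $\Psi^\mu$. Then, as $\lambda\to+\infty$,
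\begin{equation}\label{trace}
\int\chi(s)e^{is\lambda}\Tr\bigl(U(s)e^{-isP}\bigr)\,ds
=e^{iL\lambda}\lambda^\mu\sum_\gamma c_\gamma\,\frac1L\int_\gamma\sigma_\mu(U(L))+O(\lambda^{\mu-1}).
\end{equation}
The sum is over oriented closed geodesics of length $L$. The coefficient $c_\gamma$ is the primitive length times $|\det(I-\mathcal P_\gamma)|^{-1/2}\exp(-i\int_\gamma\operatorname{sub}P)$, where $\mathcal P_\gamma$ is the linearized Poincar\'e map. For $U=I$ this is \cite[Theorem 4.5]{dg}. A general $U$ just multiplies the principal symbol of the Fourier integral operator whose trace is computed there. If $P$ is real, a geodesic and its reverse have the same non-zero coefficient.

\begin{lemma}\label{xray}
Let $h$ be as in Theorem~\ref{main}. Let $P,P'\in\Psi^1$ be real, self-adjoint and isospectral, with principal symbol $|\xi|$. If $P'-P\in\Psi^\mu$ with $\mu\le0$, then $r=\sigma_\mu(P'-P)$ integrates to zero over every closed geodesic.
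\end{lemma}
\begin{proof}
The family $U(s)=e^{-isP'}e^{isP}$ satisfies $\p_sU=-iU\,e^{-isP}(P'-P)e^{isP}$. By Egorov's theorem $U(s)-I\in\Psi^\mu$. Along a closed geodesic $\gamma$ of length $L$, the principal symbol of $U(L)-I$ is $-i\int_\gamma r$ if $\mu<0$, and $\exp(-i\int_\gamma r)-1$ if $\mu=0$. Isospectrality gives $\Tr((U(s)-I)e^{-isP})=0$. Only $\gamma$ and its reverse occur in (\ref{trace}), and they contribute equally because $r$ is even. This proves the lemma for $\mu<0$.

For $\mu=0$ we obtain $\int_\gamma r\in2\pi\mathbb Z$. By the theorem of Liv\v sic~\cite{liv} there is then a continuous map $u:S^*\Sigma\to S^1$ with $Xu=iru$, so $\int_\gamma r$ is $2\pi$ times the winding number of $u$ along $\gamma$. Every class in $H^1(S^*\Sigma;\mathbb R)$ is pulled back from $\Sigma$, by the Gysin sequence; when $d=2$ this uses $\chi(\Sigma)\ne0$ on each component. Hence the winding number changes sign when $\gamma$ is reversed. The integral does not, so it vanishes.
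\end{proof}

For deformations the boundary metric need not be given in advance, and we obtain a Steklov counterpart of the rigidity theorems of~\cite{gk,cs}.

\begin{cor}\label{rigid}
Let $g_\theta$, $0\le\theta\le1$, be a smooth family of metrics on $M$ with negatively curved boundary and the same Steklov spectrum. Suppose that the boundary of $g_0$ has simple length spectrum and admissible second fundamental form. Then for each $\theta$ there is an isometry between the boundaries of $g_\theta$ and $g_0$ under which the two Taylor series agree.
\end{cor}

For real-analytic metrics we can continue into the interior, under hypotheses taken from~\cite{lu}.

\begin{cor}\label{analytic}
In Theorem~\ref{main}(ii), suppose that $M_1$ and $M_2$ are real-analytic up to the boundary. Then they have isometric collars. Suppose also that $\Sigma$ is connected, that $\pi_1(\Sigma)\to\pi_1(M_2)$ is onto, and that $M_1$ is a domain in a complete, connected, non-compact real-analytic Riemannian manifold. Then $M_1$ and $M_2$ are isometric.
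\end{cor}

Both corollaries are proved at the end of Section~\ref{generic}.

\section{Factorization and symbol calculation}

Let $\Delta$ be the non-negative Laplacian of $h$ and put $A=(1+\Delta)^{1/2}$. Following Connes and Moscovici~\cite{cm}, we expand operators in terms $DA^p$, where $D$ is a differential operator of order at most $q$ and $p\in\mathbb Z$. We say that such a term has order $q+p$ and \emph{weight} $3q+2p$. Let $\cA^w$ consist of the operators which are, modulo smoothing, asymptotic sums of terms of weight at most $w$ with orders tending to $-\infty$. The \emph{weighted symbol} of $P\in\cA^w$ is
\[
\rho_w(P)=\sum[\sigma_q(D)]\,\omega^p,
\]
summed over the terms of weight exactly $w$. It is a formal Laurent series in $\omega^{-1}$ with coefficients in the complexification of $\cR$. We give $u\,\omega^p$ the order $\deg u+p$.

\begin{lemma}\label{normal}
The weighted symbol is independent of the expansion. If $P\in\cA^w\cap\Psi^\mu$, then $P$ has an expansion whose terms have order at most $\mu$. On $S^*\Sigma$ its principal symbol is the sum of two homogeneous polynomials, of degrees $w-2\mu$ and $w-2\mu-1$.
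\end{lemma}
\begin{proof}
Rewriting $DA^p$ as $D(1+\Delta)A^{p-2}$ preserves the order and raises the weight by two. The new term contributes nothing to $\rho_w$, since its coefficient is divisible by $|\xi|^2$. So, without changing $\rho_w$, we may collect the terms of each order $\nu$ into
\[
D_\nu A^{3\nu-w}+D'_\nu A^{3\nu-w+1},
\]
where $D_\nu$ and $D_\nu'$ have orders $w-2\nu$ and $w-2\nu-1$. If the largest $\nu$ exceeds $\mu$, the principal symbols of $D_\nu$ and $D'_\nu$ sum to zero on $S^*\Sigma$. They have opposite parity, so both vanish. These two terms then contribute nothing to $\rho_w$, and may be regarded as having order $\nu-1$ and weight at most $w-3$. Repeating this, we reach $\nu=\mu$, which proves the last two statements. For the first, apply the argument to the difference of two expansions of one operator, with $\mu$ arbitrarily negative.
\end{proof}

In particular, an operator lying in $\cA^w+\Psi^{-r}$ for every $r$ lies in $\cA^w$. For Laurent series $F,G$ define
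\begin{equation}\label{bracket}
\{F,G\}=\omega^{-1}(\p_\omega F\,XG-XF\,\p_\omega G)
=\omega^{-1}\bigl(\p_\omega(F\,XG)-X(F\,\p_\omega G)\bigr).
\end{equation}

\begin{lemma}\label{calc}
The space $\cA^w$ is closed under adjoints. If $P\in\cA^w$ and $P'\in\cA^{w'}$, then $PP'\in\cA^{w+w'}$ and $[P,P']\in\cA^{w+w'-1}$, with
\[
\rho_{w+w'}(PP')=\rho_w(P)\rho_{w'}(P'),\qquad
\rho_{w+w'-1}(i[P,P'])=\{\rho_w(P),\rho_{w'}(P')\}.
\]
\end{lemma}
\begin{proof}
We use the expansion \cite[Appendix B]{cm}
\[
A^pD\sim\sum_{r\ge0}\binom{p/2}{r}(\operatorname{ad}\Delta)^r(D)\,A^{p-2r}.
\]
The operator $(\operatorname{ad}\Delta)^r(D)$ is differential of order $q+r$, so the $r$th term has both order and weight lowered by $r$. This proves the statements about adjoints and products. Next,
\[
[DA^p,D'A^{p'}]=D[A^p,D']A^{p'}-D'[A^{p'},D]A^p+[D,D']A^{p+p'}.
\]
The last term loses three units of weight. Since $i[\Delta,D]$ has principal symbol $2X\sigma_q(D)$, the first two give (\ref{bracket}).
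\end{proof}

Let $\Res F\in\cR/X\cR$ be the class of the coefficient of $\omega^{-2}$ in $F$. This is modelled on the Adler--Manin trace. The second form of (\ref{bracket}) shows that
\begin{equation}\label{res}
\Res\{F,G\}=0.
\end{equation}

Near the boundary, harmonic functions are annihilated by $\p_t^2+H\p_t-\Delta_t$, where $\Delta_t$ is the Laplacian of $h_t$ and $H=\frac12\tr(h_t^{-1}\p_th_t)$. We recall the factorization from~\cite{lu,jl}.

\begin{prop}
There is a smooth family $B(t)\in\Psi^1$, with principal symbol $|\xi|_{h_t}$, such that modulo smoothing operators $B(0)=\Lambda$ and
\[
\p_t^2+H\p_t-\Delta_t=(\p_t+H-B)(\p_t+B).
\]
\end{prop}

Equivalently,
\begin{equation}\label{riccati}
\p_tB=B^2-HB-\Delta_t.
\end{equation}
From now on such equations hold modulo smoothing operators, and we replace each family by its Taylor series, writing $B=\sum t^jB_j$. With the usual sign convention, $|\xi|^2_{h_t}=|\xi|^2+2t\,\mathrm{II}(\xi)+O(t^2)$, where $\mathrm{II}$ is the second fundamental form. We put $S=[\mathrm{II}]$.

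Consider two metrics with the same $h$, and suppose that for some $l\ge1$
\[
h^{(2)}_t-h^{(1)}_t=t^lK+O(t^{l+1}).
\]
Put $Q(\xi)=-K(\xi,\xi)$. By (\ref{riccati}) the difference $C=B^{(2)}-B^{(1)}$ satisfies
\begin{equation}\label{diff}
\p_tC=GC+CG'+E,
\end{equation}
where $G=B^{(2)}-H^{(2)}$, $G'=B^{(1)}$ and
\[
E=-(H^{(2)}-H^{(1)})B^{(1)}-(\Delta^{(2)}_t-\Delta^{(1)}_t).
\]
In terms of Taylor coefficients this reads
\begin{equation}\label{coeff}
(j+1)C_{j+1}=\sum_{i=0}^j(G_iC_{j-i}+C_{j-i}G_i')+E_j.
\end{equation}
The next formula is known~\cite{lu}. We derive it by the recursion of~\cite{jl}.

\begin{lemma}\label{principal}
The difference $\Lambda_2-\Lambda_1$ lies in $\Psi^{1-l}$. On $S^*\Sigma$ its principal symbol is $l!\,2^{-l-1}(Q+\tr K)$.
\end{lemma}
\begin{proof}
We have $E_j=0$ for $j<l-1$ and $E_j\in\Psi^2$ for all $j$. Also $E_{l-1}=-\frac l2(\tr K)B^{(1)}_0$ and $\sigma_2(E_l)=-Q$. Thus $E_j\in\Psi^{2-l+j}$.

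Suppose $C_j\in\Psi^{a+j}$ for all $j$, as is true for $a=1$, and let $c_j=\sigma_{a+j}(C_j)$. Then $c_j=0$ when $a+j>1$, and on $S^*\Sigma$ equation (\ref{coeff}) gives
\[
(j+1)c_{j+1}=2c_j+\sigma_{a+j+1}(E_j).
\]
If $a>1-l$ the last term is zero, so all the $c_j$ vanish and $a$ can be lowered by one. For $a=1-l$ we find $c_l=Q/2$, then $c_{l-1}=l(Q+\tr K)/4$, and then $c_j=(j+1)c_{j+1}/2$ for $j<l-1$.
\end{proof}

We now repeat the recursion with weights. Give $t$ the weight $-2$; that is, let $\cA^w_t$ consist of the series $\sum t^jP_j$ with $P_j\in\cA^{w+2j}$, and define $\rho_w$ term by term. Then $\p_t$ raises weights by two, $H\in\cA^0_t$, and $\Delta_t\in\cA_t^4$ has weighted symbol $\omega^2+2tS$.

\begin{lemma}\label{member}
For each metric $B\in\cA^2_t$. The difference $C$ lies in $\cA_t^{4-2l}$.
\end{lemma}
\begin{proof}
We first show that the second statement follows from the first. Put $w=4-2l$. Then $G,G'\in\cA_t^2$ and $E\in\cA_t^{w+2}$. We claim that
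\begin{equation}\label{ind}
C_j\in\cA^{w+2j}+\Psi^{1-r}
\end{equation}
for all $j$ and $r$. This is trivial for $r=0$. Assume it for a given $r$ and all indices, and for $r+1$ and the indices less than $j$. All coefficients of $G,G',C$ lie in $\Psi^1$, while $G_0-A$ and $G_0'-A$ lie in $\Psi^0$. Hence (\ref{coeff}) gives
\begin{equation}\label{step}
AC_j+C_jA\in\cA^{w+2j+2}+\Psi^{1-r}.
\end{equation}
Let $C_j''\in\Psi^{1-r}$ be the remainder in (\ref{ind}). Then $AC_j''+C_j''A$ equals some $Y\in\cA^{w+2j+2}\cap\Psi^{2-r}$ modulo $\Psi^{1-r}$. Comparing principal symbols shows that $C_j''-\frac12YA^{-1}\in\Psi^{-r}$. This is (\ref{ind}) for $r+1$, and the claim follows.

For the first statement take instead $C=B-A$ and $w=2$. This satisfies (\ref{diff}) with
\[
G=C+A-H,\qquad G'=A,\qquad E=A^2-HA-\Delta_t\in\cA^4_t.
\]
The only new terms in the induction are the products $C_iC_{j-i}$. If $0<i<j$, both factors are already known modulo $\Psi^{-r}$. In the remaining products, the remainder of $C_j$ is multiplied by an operator of order zero, because $C_0\in\Psi^0$. So (\ref{step}) holds again.
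\end{proof}

\begin{lemma}\label{airy}
Put $z=S\omega^{-3}$. Then $\rho_2(\Lambda)=\omega f(z)$, where $f$ is a universal power series beginning
\[
f(z)=1+\tfrac12z-\tfrac58z^2+\tfrac{15}8z^3+\cdots.
\]
If $l\ge2$, then the two metrics have the same $S$, and
\[
\rho_{4-2l}(\Lambda_2-\Lambda_1)=l!\,2^{-l-1}[Q]\,\omega^{-1-l}(1-e_1z+e_2z^2+\cdots),
\]
where
\[
e_1=\frac{(l+1)(l+4)}4,\qquad e_2=\frac{(l+1)(3l^3+43l^2+194l+300)}{96}.
\]
\end{lemma}
\begin{proof}
Let $b=\rho_2(B)$ and, for $l\ge2$, let $c=\rho_{4-2l}(C)$. The terms containing $H$ have too low a weight to contribute, so (\ref{riccati}) and (\ref{diff}) give
\[
\p_tb=b^2-\omega^2-2tS,\qquad \p_tc=2bc-t^l[Q].
\]
All terms of $b$ and $c$ have order at most one, and $b_0-\omega$ has order at most zero. These conditions determine the solutions. Indeed, the difference $\delta$ of two solutions of either equation satisfies $\p_t\delta=\tilde b\delta$, where $\tilde b$ has order at most one and $\tilde b_0$ begins with $2\omega$. If $\delta\neq0$, take its terms of highest order and, among them, the lowest power of $t$. This produces a non-zero term in $\tilde b\delta$ of higher order than any in $\p_t\delta$, which is impossible.

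Put $\tau=t\omega$. We seek $b=\omega\sum z^j\beta_j(\tau)$ with $\beta_0=1$ and $\beta_j$ a polynomial of degree at most $j$. For $\beta=\sum z^j\beta_j$ the equation is $\p_\tau\beta=\beta^2-1-2z\tau$. It can be solved recursively, and gives
\[
\beta_1=\tau+\tfrac12,\qquad \beta_2=-\tfrac12\tau^2-\tau-\tfrac58,\qquad
\beta_3(0)=-2\int_0^\infty e^{-2\tau}\beta_1\beta_2\,d\tau=\tfrac{15}8.
\]
Similarly $c=[Q]\omega^{-1-l}F(\tau,z)$, where $\p_\tau F=2\beta F-\tau^l$ and the coefficient of $z^j$ in $F$ is a polynomial of degree at most $l+j$. Both series satisfy the order conditions above. Solving for $F$ term by term in $z$, we obtain
\begin{align*}
F(0,z)&=\int_0^\infty\tau^l\exp\Bigl(-2\int_0^\tau\beta\Bigr)d\tau\\
&=\int_0^\infty\tau^le^{-2\tau}\Bigl(1-z(\tau^2+\tau)
+z^2\bigl(\tfrac12\tau^4+\tfrac43\tau^3+\tfrac32\tau^2+\tfrac54\tau\bigr)+\cdots\Bigr)d\tau.
\end{align*}
The stated coefficients follow from $\int_0^\infty\tau^je^{-2\tau}d\tau=j!\,2^{-j-1}$.
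\end{proof}

For the rest of this section we assume that $h$ is as in Theorem~\ref{main} and that $\Lambda_1$ and $\Lambda_2$ are isospectral. The wave trace detects only the leading term of a difference, so we remove these terms one at a time by conjugation, as in Weinstein's averaging method~\cite{we}. The point is that this can be done with control of the weight.

\begin{lemma}\label{conj}
For every $N$, the operator $\Lambda_1$ can be transformed into an element of $\Lambda_2+\Psi^{-N}$ by finitely many conjugations $P\mapsto e^{-i\Gamma}Pe^{i\Gamma}$, each with a self-adjoint $\Gamma\in\cA^{3-2l}\cap\Psi^0$.
\end{lemma}
\begin{proof}
Suppose we have reached a real self-adjoint $P\in\cA^2$ with
\[
\Lambda_2-P\in\cA^{4-2l}\cap\Psi^\mu,\qquad \mu\le1-l.
\]
By Lemmas \ref{principal} and \ref{member} we may start with $P=\Lambda_1$. The principal symbol $r$ of $\Lambda_2-P$ is real and even. By Lemma~\ref{normal} it agrees on $S^*\Sigma$ with a homogeneous polynomial of degree $4-2l-2\mu$. By Lemma~\ref{xray} and~\cite{cs}, we have $r=Xa$ there, with $a$ a real homogeneous polynomial of odd degree $q=3-2l-2\mu$.

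Choose a differential operator $D$ with principal symbol $a$ such that $iD$ is real, and set
\[
\Gamma=\tfrac12(DA^{\mu-q}+A^{\mu-q}D^*).
\]
This operator is self-adjoint, of order $\mu\le0$ and weight $q+2\mu=3-2l$, and $e^{i\Gamma}$ is a real unitary element of $\Psi^0$. Taylor's formula gives the asymptotic expansion
\begin{equation}\label{lie}
e^{-i\Gamma}Pe^{i\Gamma}\sim P+i[P,\Gamma]+\tfrac12\,i[i[P,\Gamma],\Gamma]+\cdots.
\end{equation}
Each commutator with $\Gamma$ lowers the order by at least $1-\mu$ and, by Lemma~\ref{calc}, the weight by at least $2l-2$. Hence (\ref{lie}) differs from $P$ by an element of $\cA^{4-2l}\cap\Psi^\mu$, with principal symbol $Xa=r$ on $S^*\Sigma$. The new operator therefore satisfies our hypothesis with $\mu-1$ in place of $\mu$.
\end{proof}

\begin{prop}\label{key}
Let $S$ be the class of the second fundamental form of $M_1$, and let $k=[Q]/4$. Then there are $V,W,Z$ solving (\ref{sys}), with $\epsilon=1$ if $l=1$ and $\epsilon=0$ if $l\ge2$.
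\end{prop}
\begin{proof}
Suppose first that $l=1$, and put $\lambda_i=\rho_2(\Lambda_i)=\omega f(S_i\omega^{-3})$. The conjugation (\ref{lie}) acts on $\rho_2(P)$ as the exponential of the derivation $\{\,\cdot\,,\rho_1(\Gamma)\}$. This exponential converges in powers of $\omega^{-1}$, is multiplicative, and preserves $\Res$ by (\ref{res}). Since $N$ in Lemma~\ref{conj} is arbitrary, $\Res\lambda_1^p=\Res\lambda_2^p$ for every positive integer $p$. The coefficients of $z$ in $f$, of $z^2$ in $f^4$ and of $z^3$ in $f^7$ give
\[
\Res\lambda_i=\tfrac12S_i,\qquad \Res\lambda_i^4=-S_i^2,\qquad \Res\lambda_i^7=\tfrac{35}8S_i^3.
\]
Thus $S_2^j-S_1^j\in X\cR$ for $j=1,2,3$. Now $S_2=S_1+2k$. With $T=S_1+k$, these three differences are $2k$, $4Tk$ and $6T^2k+2k^3$. This is (\ref{sys}) with $\epsilon=1$.

Now let $l\ge2$. The conjugations do not change $\lambda=\rho_2(\Lambda_1)$, and only the first commutator in (\ref{lie}) can have weight $4-2l$. So, up to terms of arbitrarily low order, $\rho_{4-2l}(\Lambda_2-\Lambda_1)$ has the form $\{\lambda,a\}$. Since $(p+1)\lambda^p\{\lambda,a\}=\{\lambda^{p+1},a\}$, it follows that
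\[
\Res\bigl(\lambda^p\rho_{4-2l}(\Lambda_2-\Lambda_1)\bigr)=0\qquad(p\ge0).
\]
Take $p=l-1+3j$. By Lemma~\ref{airy} we obtain $J_jS^j[Q]\in X\cR$, where $J_j$ is the coefficient of $z^j$ in $f^p\,(1-e_1z+e_2z^2+\cdots)$. As $f^p=1+\frac p2z+\frac{p(p-6)}8z^2+\cdots$, we have $J_0=1$ and
\begin{align*}
J_1&=\frac{l+2}2-e_1=-\frac{l(l+3)}4,\\
J_2&=\frac{(l+5)(l-1)}8-\frac{l+5}2\,e_1+e_2=\frac{l(3l^3+34l^2+129l+194)}{96}.
\end{align*}
None of these vanishes, so $k$, $Sk$ and $S^2k$ lie in $X\cR$. In both cases we may take real parts to make $V,W,Z$ real.
\end{proof}

\noindent{\em Proof of Theorem~\ref{main}(ii).}
Suppose that the Taylor series differ, and take $l\ge1$ with $K\not\equiv0$. If the second fundamental form of $M_1$ is admissible, Proposition~\ref{key} gives $[Q]=0$, so $K=\phi h$ for some function $\phi$. By Lemmas \ref{xray} and \ref{principal}, the function $(d-1)\phi$ integrates to zero over every closed geodesic. Hence $\phi=0$, a contradiction.

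Now let both metrics be Einstein, and apply the same two lemmas with $l=1$ and $K=-2(\mathrm{II}_2-\mathrm{II}_1)$. They show that $(\tr K)h-K$ is the symmetrized covariant derivative of a $1$-form. By the Codazzi equation it is also divergence-free, so it is orthogonal to itself in $L^2$. Taking the trace, we find $K=0$. The Gauss equation then shows that the two Einstein constants agree, as $n>2$. Finally, the tangential Einstein equations express $\p_t^2h_t$ in terms of $h_t$, $\p_th_t$, tangential derivatives and that constant. They therefore determine the remaining Taylor coefficients. \qed

\section{Admissible boundaries}\label{generic}

It remains to show that (\ref{sys}) is overdetermined when $d\ge3$. We do this by counting jets at one point $x\in\Sigma$. The fibre $R_x=\bigoplus_jR^j_x$ is the quotient of a real polynomial ring by $|\xi|^2$. For a non-zero real linear form $\ell$, the ring $R_x/(\ell)$ is the same quotient in $d-1\ge2$ variables. A sum of two or more squares of variables is irreducible over $\mathbb R$, so both rings are integral domains.

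Let $J^N(R^j)$ be the space of $N$-jets of sections at $x$. Let $\mathcal B_x\subset J^{N-1}(R^2)$ be the set of jets $S=T-\epsilon XV$, with $\epsilon\in\{0,1\}$, $T\in J^{N-1}(R^2)$ and $V\in J^N(R^1)$, for which one of the following holds.
\begin{enumerate}
\item[(a)] The $(N-2)$-jet of $XT$ is zero.
\item[(b)] Both $k=XV$ and $XT$ are non-zero at $x$, and there are $W\in J^N(R^3)$ and $Z\in J^N(R^5)$ such that the last two equations of (\ref{sys}) hold as $(N-1)$-jets.
\end{enumerate}

\begin{lemma}\label{count}
If $d\ge3$, there is an $N$ depending only on $d$ such that $\mathcal B_x$ lies in a proper algebraic subset of $J^{N-1}(R^2)$.
\end{lemma}
\begin{proof}
The set $\mathcal B_x$ is semialgebraic, so it suffices to estimate its dimension; see~\cite{bcr}. Let $\nu$ be the dimension of the space of scalar $(N-1)$-jets, so that $\nu\sim N^d/d!$. The constants in all error terms below depend only on $d$. The jets $V$ have dimension $d\nu+O(N^{d-1})$. We claim that for fixed $\epsilon$ and $V$ the possible jets $T$ have dimension at most $\nu+O(N^{d-1})$. As the rank of $R^2$ is $d(d+1)/2-1\ge d+2$, this will prove the lemma for large $N$.

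Take coordinates $y=(y_1,y')$ centred at $x$, and trivialize the bundles by an orthonormal frame. Freezing the coefficients of the first order part of $X$ at $x$ gives $X_0=\ell\,\p_1+X'$. Here $\ell$ is the linear form corresponding to $dy_1$, and $X'$ differentiates only in $y'$.

In case (a), the jet $T$ is determined by its restriction to $y_1=0$. For if that restriction vanishes and $T\ne0$, take the homogeneous part of $T$ of lowest degree, and in it the lowest power $y_1^a$, where $a\ge1$. Its coefficient is annihilated by $\ell$, which is impossible. Thus these jets have dimension $O(N^{d-1})$.

In case (b), the set of solutions $(T,W,Z)$ is a finite union of manifolds. It suffices to bound, at each of its points, the dimension of the space of solutions of the linearized equations
\[
X\dot W=k\dot T,\qquad X\dot Z=2Tk\dot T.
\]
Extend $T$ to a section, put $u=2XT$, and replace $\dot Z$ by $Y=2T\dot W-\dot Z\in J^N(R^5)$. The equations become
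\begin{equation}\label{lin}
X\dot W=k\dot T,\qquad XY=u\dot W,
\end{equation}
again as $(N-1)$-jets. The product $k(x)u(x)$ is non-zero in $R_x$, so it does not vanish at some complex covector $\zeta$ with $h(\zeta,\zeta)=0$. As $d\ge3$, we can choose the coordinates so that $\ell(\zeta)=0$. Then $\ell$ divides neither $k(x)$ nor $u(x)$. Fix a linear functional $\pi$ on $R^2_x$ with $\pi(\ell^2)\ne0$, and impose the conditions
\begin{equation}\label{cond}
\pi(\dot T)=0,\qquad \dot W|_{y_1=0}=0,\qquad Y|_{y_1=0}=0.
\end{equation}
There are $\nu+O(N^{d-1})$ of these. We show that they force the homogeneous parts $\dot T^{(m-1)}$, $\dot W^{(m)}$ and $Y^{(m+1)}$ to vanish for all $m\le N-1$. Only $O(N^{d-1})$ Taylor coefficients then remain, and the claim follows.

Suppose not, and take the least $m$ for which one of these parts is non-zero. By (\ref{lin}),
\[
X_0\dot W^{(m)}=k(x)\dot T^{(m-1)},\qquad X_0Y^{(m+1)}=u(x)\dot W^{(m)}.
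\]
Write
\[
\dot T^{(m-1)}=\sum_{a\ge1}\frac{t_a\,y_1^{a-1}}{(a-1)!},\qquad
\dot W^{(m)}=\sum_{a\ge1}\frac{w_a\,y_1^a}{a!},\qquad
Y^{(m+1)}=\sum_{a\ge0}\frac{\eta_a\,y_1^{a+1}}{(a+1)!},
\]
with coefficients depending on $y'$, and set $t_0=w_0=0$. For the least $a$ with $(t_a,w_a,\eta_a)\ne0$ the terms containing $X'$ drop out, leaving
\[
\ell w_a=k(x)t_a,\qquad \ell\eta_a=u(x)w_a.
\]
Because $R_x/(\ell)$ and $R_x$ are domains, the first equation gives $t_a=\ell v$ and $w_a=k(x)v$, with $v$ of degree one. The second then shows that $\ell$ divides $v$. Hence $t_a$ is a scalar multiple of $\ell^2$, and it vanishes by (\ref{cond}). So do $w_a$ and $\eta_a$, a contradiction.
\end{proof}

\noindent{\em Proof of Theorem~\ref{main}(i).}
Choose a countable dense set of points $x_i\in\Sigma$. Suppose that the jet of $S$ at $x_i$ lies outside $\mathcal B_{x_i}$ for every $i$, and that (\ref{sys}) has a solution with $k\not\equiv0$. If $XT$ vanishes throughout the open set where $k\ne0$, then (a) holds at every point of that set. Otherwise (b) holds on a non-empty open set. In either case we have a contradiction at some $x_i$, so the tensor is admissible.

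By Lemma~\ref{count}, the condition at each $x_i$ holds on an open dense set of tensors. It also holds almost everywhere in any translate of $\mathcal E$, because $\mathcal E$ maps linearly onto $J^{N-1}(R^2)$. Taking the intersection over $i$ completes the proof. \qed

\medskip
\noindent{\em Proof of Corollary~\ref{rigid}.}
Let $h^\theta$ be the boundary metric of $g_\theta$. For each non-trivial unoriented free homotopy class $\gamma$ in $\Sigma$, let $L_\gamma(\theta)$ be the length of its closed geodesic. There is a constant $C$, independent of $\gamma$, with $|\p_\theta\log L_\gamma|\le C$. We show that every $L_\gamma$ is constant.

If $L_\gamma$ is not constant, let $\theta_\gamma$ be the infimum of those $\theta$ with $L_\gamma(\theta)\ne L_\gamma(0)$. Suppose no other class has the same length at $\theta_\gamma$. This remains true for nearby $\theta$, and by (\ref{trace}) the length $L_\gamma(\theta)$ then lies in the singular support of the wave trace. That set is discrete and independent of $\theta$. So $L_\gamma$ is constant near $\theta_\gamma$, contrary to the definition of $\theta_\gamma$.

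There is therefore another class $\gamma'$ with $L_{\gamma'}(\theta_\gamma)=L_\gamma(0)$. As the length spectrum of $h^0$ is simple, we have $\theta_{\gamma'}<\theta_\gamma$, and
\[
|\log L_{\gamma'}(0)-\log L_\gamma(0)|\le C(\theta_\gamma-\theta_{\gamma'}).
\]
Repeating the argument yields infinitely many distinct classes of bounded length, which is impossible.

Thus $\p_\theta h^\theta$ integrates to zero over all closed geodesics of $h^\theta$. By~\cite{cs} it is the Lie derivative of $h^\theta$ along a vector field. This field depends smoothly on $\theta$ by ellipticity, as there are no Killing fields. Its flow identifies $h^\theta$ with $h^0$, and Theorem~\ref{main}(ii) applies. \qed

\medskip
\noindent{\em Proof of Corollary~\ref{analytic}.}
Both families $h_t$ are analytic in $t$, so they agree for small $t$. This gives an isometry $\varphi$ from a collar in $M_2$ to a collar in $M_1$. The rest of the argument follows~\cite{lu}.

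Let $\widetilde M$ be the complete manifold containing $M_1$. A germ of an isometry into a complete real-analytic manifold can be continued along any path \cite[Chapter VI]{kn}. Loops in the collar generate $\pi_1(M_2)$, so we obtain a local isometry $\varphi:M_2\to\widetilde M$. The number of preimages of a point is locally constant on $\widetilde M\setminus\Sigma$, and rises by one on crossing $\Sigma$ into $M_1$. The set $\widetilde M\setminus M_1$ is connected and is not contained in the compact set $\varphi(M_2)$. The number is therefore zero outside $M_1$ and one inside, and $\varphi$ is an isometry onto $M_1$. \qed

\end{document}
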